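\documentclass[11pt,a4paper]{article}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}

\newtheorem{Lema}{Lemma}[section]
\newtheorem{Prop}[Lema]{Proposition}
\newtheorem{Theo}{Theorem}
\renewcommand{\theTheo}{\Alph{Theo}}

\newcommand{\C}{\mathcal{C}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\chr}{\operatorname{chr}}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\wh}{\widehat}

\title{Edge-preserving maps of curve graphs below twice the genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $S_1$ and $S_2$ be orientable surfaces of finite type and of genera $g_1$ and $g_2$, and let $\kappa$ be the complexity of $S_2$. Assume $g_2\le 2g_1-C\log\kappa$, where $C$ is a universal constant. We prove that every edge-preserving map $\C(S_1)\to\C(S_2)$ is induced by a homeomorphism on a subsurface of genus at least $2g_1-g_2$, after capping holes and discarding a set of curves of chromatic number $O(\kappa\log\kappa)$. We also prove that such a map exists if and only if neither the genus nor the absolute Euler characteristic decreases. The threshold $2g_1$ is optimal up to the logarithmic term, and so is the genus $2g_1-g_2$ when $g_2\le 3g_1/2$. Rigidity on the whole surface already fails for $g_2=g_1+1$.
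\end{abstract}

\section*{Introduction}

We denote by $S_{g,n}$ the connected orientable surface of genus $g$ with $n$ punctures, and by $\kappa(S_{g,n})=3g-3+n$ its complexity. The \emph{curve graph} $\C(S)$, which goes back to Harvey \cite{Harvey}, has a vertex for each isotopy class of essential simple closed curves on $S$, and an edge for each pair of distinct classes with disjoint representatives. An \emph{edge-preserving map} is a graph homomorphism. It need not be injective, and it may send intersecting curves to disjoint ones.

Ivanov \cite{Ivanov}, Korkmaz \cite{Korkmaz} and Luo \cite{Luo} showed that, apart from a few small surfaces, automorphisms of $\C(S)$ come from homeomorphisms. This was extended to superinjective maps by Irmak \cite{Irmak1} and by Behrstock and Margalit \cite{BM}, and to locally injective maps by Shackleton \cite{Shack}. Hern\'andez Hern\'andez \cite{HH1} then removed every injectivity assumption: if $S_1$ has genus at least $3$ and $\kappa(S_2)\le\kappa(S_1)$, every edge-preserving map $\C(S_1)\to\C(S_2)$ is induced by a homeomorphism. Low genus is treated in \cite{Irmak2,Irmak3,HH2}.

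All these results rely on the complexity not increasing, which forces pants decompositions to be sent to pants decompositions. For homomorphisms of pure mapping class groups a much larger range is understood. Aramayona and Souto \cite{AS} proved that the nontrivial ones are induced by embeddings when the source has genus $g\ge6$ and the target has genus at most $2g-2$; see also \cite{dP}. In this article we reach asymptotically the same range for edge-preserving maps, with no group action available.

Two known constructions dictate the form of the conclusion. The first is \emph{puncturing} (see \cite{RS}): removing from a hyperbolic surface a point that lies on no simple closed geodesic gives an edge-preserving map $\C(S_{g,n})\to\C(S_{g,n+1})$. So we have to forget holes, and we write $\wh W$ for the closed surface obtained from $W$ by filling its punctures and capping its boundary. For the second, write $\chr(E)$ for the chromatic number of the subgraph spanned by a set of curves $E$. If $\chr(E)=m$ and the target has room for $m$ more disjoint curves, then $E$ can be sent to those curves (cf.\ \cite{Shack}). So we have to allow exceptions.

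Accordingly, we say $\varphi\colon\C(S_1)\to\C(S_2)$ is \emph{$K$-standard on a subsurface $Z\subset S_1$} if there are a subsurface $Y\subset S_2$, a homeomorphism $f\colon\wh Z\to\wh Y$ and a set $E\subset\C(Z)$ with $\chr(E)\le K$, such that for all $a\in\C(Z)\setminus E$ the curve $\varphi(a)$ lies in $Y$ and is isotopic in $\wh Y$ to $f(a)$.

\begin{Theo}\label{TheoA}
There are universal constants $C_0$ and $C$ with the following property. Let $S_1=S_{g_1,n_1}$ and $S_2=S_{g_2,n_2}$ be such that $g_1\ge3$, $\kappa:=\kappa(S_2)\ge2$ and
\begin{equation}\label{range}
g_2\le 2g_1-C\log\kappa .\tag{$*$}
\end{equation}
If $\varphi\colon\C(S_1)\to\C(S_2)$ is edge-preserving, then $g_1\le g_2$ and $\varphi$ is $(C_0\kappa\log\kappa)$-standard on a subsurface $Z$ of genus at least $2g_1-g_2$. If $g_1=g_2$, we can take $Z=S_1$.
\end{Theo}

Thus each extra handle of the target spoils at most one handle of the source. For fixed $\varepsilon>0$, condition \eqref{range} allows $S_2$ to have genus $(2-\varepsilon)g_1$ together with exponentially many punctures. The exceptional set is negligible in the sense that the chromatic number of $\C(Z)$ is exponential in the genus of $Z$ (Lemma \ref{realise}).

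In the same range we determine exactly when edge-preserving maps exist.

\begin{Theo}\label{TheoB}
Let $S_1$ and $S_2$ be as in Theorem \ref{TheoA}. There is an edge-preserving map $\C(S_1)\to\C(S_2)$ if and only if $g_1\le g_2$ and $2g_1+n_1\le 2g_2+n_2$.
\end{Theo}

If moreover $\kappa(S_2)\le\kappa(S_1)$, both inequalities are equalities and the surfaces are homeomorphic, as in \cite{HH1}.

By analogy with \cite{AS}, one would expect to be able to take $Z=S_1$ throughout Theorem \ref{TheoA}. This is false, and the losses in the theorem are largely unavoidable.

\begin{Theo}\label{TheoC}
For each $K\ge2$ there is an integer $u=O(\log K)$ such that, for all $g\ge u$, there exist:
\begin{enumerate}
\item an edge-preserving map $\C(S_{g,0})\to\C(S_{2g-1,0})$ that is $K$-standard on no subsurface of genus greater than $u$;
\item for each $g\le h\le 3g/2$, an edge-preserving map $\C(S_{g,0})\to\C(S_{h,0})$ that is $K$-standard on no subsurface of genus greater than $2g-h+u$;
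\item an isomorphism of $\C(S_{g,1})$ onto a full subgraph of $\C(S_{g+1,1})$ that is not $K$-standard on $S_{g,1}$.
\end{enumerate}
\end{Theo}

The logarithm in \eqref{range} also has the right order. Gaster, Greene and Vlamis proved that $\chr(\C(S_{g,0}))\le g4^g$ \cite[Theorem 1.5]{GGV}, so $\C(S_{g,0})$ maps to a multicurve on a sphere of complexity $g4^g$.

Our constant $C$ is effective but enormous. Theorems \ref{TheoA} and \ref{TheoB} therefore concern large genus, and do not replace \cite{HH1} for small surfaces. We do not know whether the genus $2g_1-g_2$ is optimal for $3g_1/2<g_2<2g_1$.

In Section \ref{sec:graphs} we construct abstract graphs of large chromatic number. In Section \ref{sec:curves} we realise them by curves, and deduce that sets of small chromatic number can be avoided in the usual connectivity arguments. In Section \ref{sec:maps} we remove handles from $S_1$ for as long as each removal frees two handles of $S_2$. When this stops, $\varphi$ respects intersection one and Dehn twists on most curves, and we recover the homeomorphism from this.

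\section{Graphs of large chromatic number}\label{sec:graphs}

The lower bound of order $g\log g$ for the chromatic number of the curve graph given in \cite{GGV} is too weak for our purposes, so we prove the estimate we need.

Fix $q\ge2$ and let $V=\{1,\dots,q\}^2$. For $x\in V^n$ write $x_i=(x_i^-,x_i^+)$. We define a graph $\Gamma_n$ on $V^n$ as follows. Let $x\ne y$, and let $i_1<\dots<i_m$ be the positions where they differ. Then $x$ and $y$ are adjacent if there are signs $s_0,\dots,s_m\in\{\pm1\}$ with $s_0=s_m$ and
\begin{equation}\label{adj}
s_{r-1}(y_{i_r}^--x_{i_r}^-)>0,\qquad s_r(y_{i_r}^+-x_{i_r}^+)>0\qquad(1\le r\le m).
\end{equation}

\begin{Prop}\label{chromatic}
There is $q$ such that $\chr(\Gamma_n)\ge2^n$ for all $n\ge1$.
\end{Prop}

\begin{proof}
We use the positive semidefinite method of Hoffman and Lov\'asz (see \cite{Lovasz}). Norms are operator norms, and $\one$ is the all-ones vector.

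\emph{One coordinate.} Let $U_+$ be the $q\times q$ matrix with $(a,b)$ entry $1/(b-a)$ for $b>a$ and $0$ otherwise. Let $U_-$ be its transpose and $L=\sum_{d=1}^{q-1}1/d$. Then $\|U_\pm\|\le L$ and $\langle U_+\one,\one\rangle\ge q(L-1)$. The Toeplitz matrices $(U_+\pm U_-)/2$ have, up to a unimodular factor in the second case, the symbols
\[
\sum_{d\ge1}\frac{\cos d\theta}{d}=-\log\Big(2\sin\frac\theta2\Big)\ge-1,\qquad
\sum_{d\ge1}\frac{\sin d\theta}{d}=\frac{\pi-\theta}{2}\qquad(0<\theta<2\pi).
\]
Hence $P_0=I+(U_++U_-)/2$ is positive semidefinite and $\|U_\pm-P_0\|\le3$. On $\R^V$ put
\[
M_{s,s'}=\lambda\,U_s\otimes U_{s'},\quad P=\lambda\,P_0\otimes P_0,\quad D_{s,s'}=M_{s,s'}-P,\quad\text{where }\lambda=\frac1{480(2L+1)}.
\]
Then $P$ is positive semidefinite, $D_{s,s'}^{T}=D_{-s,-s'}$, and $\|D_{s,s'}\|\le3\lambda(2L+1)=1/160$. We fix $q$ so large that $\lambda(L-1)^2\ge2$, which gives $\langle M_{+,+}\one,\one\rangle\ge2|V|$.

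\emph{Several coordinates.} For $\ell\ge1$ and $J=\{i_1<\dots<i_m\}\subset\{1,\dots,\ell-1\}$, set $i_0=0$, $i_{m+1}=\ell$ and $w_\ell(J)=\prod_{r=0}^m(i_{r+1}-i_r)^{-2}$. For $N\in\{M,D\}$ define on $(\R^V)^{\otimes(\ell-1)}$
\[
B_\ell^{s,s'}(N)=\sum_J w_\ell(J)\sum_{\substack{s_0,\dots,s_m\\ s_0=s,\ s_m=s'}}N(J;s_0,\dots,s_m),
\]
where $N(J;s_0,\dots,s_m)$ has the factor $N_{s_{r-1},s_r}$ in position $i_r$ and the identity elsewhere. The term $J=\emptyset$ is $\delta_{s,s'}\ell^{-2}I$. Since $\sum_{j=1}^{\ell-1}j^{-2}(\ell-j)^{-2}\le16\ell^{-2}$, induction gives $\sum_{|J|=m}w_\ell(J)\le16^m\ell^{-2}$. Therefore
\begin{equation}\label{error}
\ell^2B_\ell^{s,s'}(D)=\delta_{s,s'}I+R_\ell^{s,s'},\qquad
\sum_{s,s'}\|R_\ell^{s,s'}\|\le\sum_{m\ge1}2^{m+1}\Big(\frac{16}{160}\Big)^m=\frac12 .
\end{equation}

We claim that $A=\sum_sB_{n+1}^{s,s}(M)$ is positive semidefinite. Substitute $M_{s,s'}=P+D_{s,s'}$, expand, and group the terms by the set $G$ of positions carrying $P$. The group $G=\emptyset$ sums to $\sum_sB_{n+1}^{s,s}(D)$. Suppose $G\neq\emptyset$. As $P$ does not depend on the signs, the sums over the different gaps of $G$ are independent, except that the first and last gaps are linked by $s_0=s_m$. So the group sums to a tensor product of copies of $P$, of one operator $\sum_{s,s'}B_\ell^{s,s'}(D)$ for each inner gap, and of one operator
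\[
\sum_{s,s',s''}B_\ell^{s,s'}(D)\otimes B_{\ell'}^{s'',s}(D)
\]
for the two outer gaps. Each of these three kinds of sums is symmetric, because transposition reverses all signs. By \eqref{error}, each is a positive multiple of an operator within $\frac12+\frac12+\frac14$ of $2I$. This proves the claim.

The diagonal entries of $A$ equal $2(n+1)^{-2}$, and its off-diagonal entries vanish outside the edges of $\Gamma_n$. All terms in the definition of $A$ have nonnegative entries, and one of them is $M_{+,+}^{\otimes n}$. If $\one_1,\dots,\one_k$ are the indicator vectors of the classes of a proper colouring, the Cauchy--Schwarz inequality for $A$ gives
\[
2^n|V|^n\le\langle A\one,\one\rangle\le k\sum_{j=1}^k\langle A\one_j,\one_j\rangle=\frac{2k|V|^n}{(n+1)^2}.
\]
Thus $k\ge2^n$.
\end{proof}

We keep this value of $q$ for the rest of the article.

\section{The curve graph}\label{sec:curves}

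We identify curves with their isotopy classes, and write $i(a,b)$ for the geometric intersection number. Subsurfaces are connected and may contain punctures. Those whose curve graph we consider have essential boundary, so that $\C(Z)\subset\C(S)$; the case $Z=S$ is allowed. A \emph{hole} is a puncture or a boundary component. A \emph{block} is a compact subsurface with exactly one boundary component, and a \emph{handle} is a block of genus one.

Let $\N(Z)$ be the set of curves that are nonseparating in $Z$. In genus at least $2$ it spans a connected graph \cite[Theorem 4.4]{FM}. Curves $a$ and $b$ are \emph{dual} if $i(a,b)=1$. In that case their Dehn twists satisfy
\begin{equation}\label{braid}
\tau_a(b)=\tau_b^{-1}(a).
\end{equation}

Let $W$ have genus at least $2$, and let $\Mod(W)$ be its mapping class group, fixing the boundary and the punctures. The Lickorish--Humphries generators \cite[Section 4.4]{FM} show that $\Mod(W)$ is generated by the twists along finitely many nonseparating curves that pairwise intersect at most once. By change of coordinates, we can require either one of the following.
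\begin{itemize}
\item[(G1)] The curves meet a given arc between two distinct boundary components at most once each.
\item[(G2)] If $W$ is a rectangle with handles and holes, divided by horizontal arcs into strips of genus one, with all the inner holes in the first strip, then each curve lies in the union of two consecutive strips.
\end{itemize}

\subsection{Colouring sets of curves}

\begin{Lema}\label{realise}
Let $W\subset S$ be a subsurface of genus at least $q^4n$, and let $j$ be an embedded arc meeting $W$ exactly in its two endpoints. There is a finite set $X$ of curves with $\chr(X)\ge2^n$, each of which is the union of $j$ and an arc in $W$, and is dual to some curve in $W$.
\end{Lema}

\begin{proof}
Draw points $v_0,\dots,v_n$ from left to right in a rectangle, and join $v_0$ to the left side and $v_n$ to the right side. Join $v_{i-1}$ to $v_i$ by $q^2$ edges indexed by $V$, any two crossing at most once. Do this so that an edge with larger first coordinate leaves $v_{i-1}$ higher, and an edge with larger second coordinate reaches $v_i$ higher. Remove each crossing by adding a handle as a bridge, and let each edge run once over a further handle of its own. The result has genus at most $q^4n$, so it embeds in $W$ with its left and right sides at the endpoints of $j$.

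Each $x\in V^n$ selects a path from left to right, which $j$ closes to a curve $c_x$. The private handles show that $c_x$ has a dual in $W$, and that the $c_x$ have distinct homology classes modulo $2$. Let $x$ and $y$ be adjacent in $\Gamma_n$. Their paths have $m+1$ common stretches, numbered $0,\dots,m$, some of which may be single points. Along the $r$-th, push the path of $y$ above that of $x$ if $s_r=1$, and below it otherwise. By \eqref{adj} the paths become disjoint, and as $s_0=s_m$ they close up disjointly along $j$. So $x\mapsto c_x$ is edge-preserving, and Proposition \ref{chromatic} applies.
\end{proof}

In the other direction we use two results of \cite[Theorems 1.3 and 1.8]{GGV}. The separating curves of a surface of Euler characteristic $-m<0$ have chromatic number $O(m\log(m+1))$, and $\chr(\N(S_{2,0}))=4$. The next lemma is a simple relative of the colouring of homologous curves given there.

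\begin{Lema}\label{fibres}
Let $Y$ have $p$ holes and let $\gamma\in\N(\wh Y)$. The set of curves of $Y$ isotopic to $\gamma$ in $\wh Y$ has chromatic number at most $p+1$. If $Y$ has genus at most $2$, then $\chr(\N(Y))\le4(p+1)$.
\end{Lema}

\begin{proof}
View the holes as marked points of $\wh Y$, and pass to the annular cover corresponding to $\gamma$. For each curve $a$ in the set choose a closed lift. Let $\nu(a)$ be the signed number of lifted marked points between this lift and a fixed core curve. Suppose $a$ and $a'$ are adjacent. In genus at least $2$ they cobound an annulus containing between $1$ and $p$ marked points, and it lifts homeomorphically to the annulus between their unique closed lifts. So $\nu$ modulo $p+1$ is a proper colouring. In genus $1$ both complementary annuli contain marked points, so $p\ge2$ and $\nu$ modulo $p$ is a proper colouring. For the last claim, pair these colours with a proper $4$-colouring of the disjointness graph on $\N(\wh Y)$.
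\end{proof}

\subsection{Avoiding small sets}\label{sub:small}

Fix $\Lambda\ge1$ and put $t=q^4\lceil\log_2(\Lambda+1)\rceil$. A set of curves is \emph{small} if its chromatic number is at most $\Lambda$, and \emph{large} otherwise. Lemma \ref{realise} produces a large set whenever $W$ has genus at least $t$. In this subsection $Z$ is a subsurface of genus $k\ge2t+2$, and the given curves belong to $\N(Z)$. We write $\D(c)$ for the set of curves of $Z$ dual to $c$.

\begin{Lema}\label{large}
The following sets are large.
\begin{enumerate}
\item $\D(a)\cap\D(a')$, if $i(a,a')=0$.
\item $\{y\in\D(c): i(y,x)=i(y,x')=0\}$, if $x,x'\in\D(c)$ and $i(x,x')=0$.
\item The set of $y\in\D(c)$ disjoint from $x\cup s$ and with $Z\setminus(x\cup y)$ connected, if $c$ and $s$ are disjoint curves dual to $x$ and $Z\setminus(c\cup s)$ is connected.
\end{enumerate}
\end{Lema}

\begin{proof}
We specify $W$ and $j$ in Lemma \ref{realise}. Cutting $Z$ along one or two disjoint nonseparating curves leaves a component of genus at least $(k-1)/2\ge t$, which borders all of them. Cutting further along an arc between two distinct boundary components changes neither connectedness nor genus.

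In (1), if $a=a'$, cut along $a$ and let $j$ cross it. If $a\cup a'$ separates, let $W$ be a side of largest genus and let $j$ run through the other side, crossing $a$ and $a'$ once. Otherwise cut along $a$, $a'$ and an arc joining them, and let $j$ be that arc, prolonged across both curves.

In (2), cut along $x\cup x'$, take a component of largest genus, and cut it along its one or two arcs of $c$. In (3), cut along $c\cup s$ and then along the two arcs of $x$. In both cases the endpoints of the arcs lie on pairwise distinct boundary components, and $j$ is a short arc across $c$. In (3), the dual of $y$ in $W$ shows that $y$ does not separate $Z\setminus x$.
\end{proof}

\begin{Lema}\label{connected}
If $B$ is small, then $\D(c)\setminus B$ spans a nonempty connected graph.
\end{Lema}

\begin{proof}
We apply Putman's connectivity argument \cite{Putman} twice. For $x\in\D(c)$ let $L(x)$ be the set of $y\in\D(c)$ disjoint from $x$ and with $Z\setminus(x\cup y)$ connected. We first show that $L(x)\setminus B$ is nonempty and connected.

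Cutting $Z$ along $c\cup x$ gives a rectangle $W$ with $k-1$ handles and some holes, whose vertical sides come from $c$. The elements of $L(x)$ are represented by the nonseparating arcs between the midpoints of these sides, so $\Mod(W)$ is transitive on $L(x)$. Divide $W$ into strips as in (G2). Let $X^-$ and $X^+$ consist of the elements of $L(x)$ that can be drawn in the first $t$ strips and in the last $t$ strips, respectively. Both are large, and no curve of one intersects a curve of the other. So for every $h\in\Mod(W)$ the set $X_h=h(X^-\cup X^+)\setminus B$ is connected and meets both $h(X^-)$ and $h(X^+)$. Since $k-1\ge2t+1$, each generator $\sigma$ from (G2) fixes $X^-$ or $X^+$ pointwise. Thus $X_{h\sigma^{\pm1}}$ meets $X_h$, and $L(x)\setminus B=\bigcup_hX_h$ is connected.

Let $[x]$ be the component of $\D(c)\setminus B$ containing $L(x)\setminus B$. If $x\notin B$ then $x\in[x]$, so it suffices to show that $[x]$ does not depend on $x$. Let $Z_c$ be $Z$ cut along $c$. The group $\Mod(Z_c)$ is transitive on $\D(c)$. Fix $x$, and take generators $\tau_s$ as in (G1) for the arc $x$. Either $\tau_s$ fixes $x$, or Lemma \ref{large}(3) gives a large subset of $L(x)$ fixed by $\tau_s$. In both cases $L(x)\cap L(\tau_s^{\pm1}x)$ is large. Hence $[hx]=[h\tau_s^{\pm1}x]$ for all $h\in\Mod(Z_c)$, and the lemma follows.
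\end{proof}

\section{Edge-preserving maps}\label{sec:maps}

In Subsection \ref{sub:tight} we introduce tight subsurfaces, and in Subsection \ref{sub:data} we prove that an edge-preserving map is standard on them. The remaining subsections contain the proofs of the three theorems.

Until Subsection \ref{sub:C}, $\varphi\colon\C(S_1)\to\C(S_2)$ is edge-preserving and $g_1\ge3$. Since $\varphi$ is injective on pants decompositions, $\kappa\ge\kappa(S_1)\ge n_1+6$. Note also that $\chr(\varphi^{-1}(A))\le\chr(A)$ for every $A\subset\C(S_2)$.

\subsection{Tight subsurfaces}\label{sub:tight}

Give $S_2$ a complete hyperbolic metric of finite area. For a subsurface $Z\subset S_1$, divide the geodesics in $\varphi(\N(Z))$ into classes under the equivalence relation generated by crossing. Each class with more than one element fills a connected open subsurface bounded by geodesics. These subsurfaces are pairwise disjoint, and we call their union $F(Z)$. The following properties are immediate:
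\begin{itemize}
\item at most $\kappa$ curves of $\varphi(\N(Z))$ lie outside $F(Z)$;
\item a simple closed geodesic crossing no curve of $\varphi(\N(Z))$ is disjoint from $F(Z)$;
\item if $Z'\subset Z$, then $F(Z')\subset F(Z)$.
\end{itemize}
Let $\wh F(Z)$ be the disjoint union of the surfaces $\wh Y$, where $Y$ runs over the components of $F(Z)$ of genus at least $2$. Summing over these components, put
\[
\rho(Z)=\sum_Y(\operatorname{genus}(Y)-1)=-\tfrac12\chi(\wh F(Z)).
\]
Clearly $0\le\rho(Z)\le\max(0,g_2-1)$.

A curve $a\in\N(Z)$ is \emph{good} (for $Z$) if $\varphi(a)$ is a nonseparating curve of a component of $F(Z)$ of genus at least $3$, and \emph{bad} otherwise. For good $a$, let $\psi(a)$ be the class of $\varphi(a)$ in $\wh F(Z)$. The map $\psi$ preserves intersection number zero.

The absolute Euler characteristics of the components of $F(Z)$ add up to at most $\kappa+1$, and also $|\chi(Z)|\le\kappa+1$. So Lemma \ref{fibres} and the bound for separating curves give a universal constant $C_0$ such that, for $K=\frac12C_0\kappa\log\kappa$ and every $Z$, each of the following has chromatic number at most $K$:
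\begin{center}
the set of bad curves, each fibre of $\psi$, and the set of separating curves of $Z$.
\end{center}
We use Subsection \ref{sub:small} with $\Lambda=\kappa K$. A union of at most $\kappa$ of these sets, or of their images under homeomorphisms, is then small. Put $k_0=2t+2$, so that $k_0=O(\log\kappa)$.

\begin{Lema}\label{drop}
If $Z'\subset Z$, then $\rho(Z')\le\rho(Z)$. Suppose moreover that $\rho(Z')\ge\rho(Z)-1$. Then the curves $\psi(a)$, for $a$ good for $Z$ and disjoint from $Z'$, lie in a common handle of $\wh F(Z)$, provided there is such an $a$.
\end{Lema}

\begin{proof}
In $\wh F(Z)$ take compact cores of the components of $F(Z')$ of genus at least $2$, and add all complementary discs to them. Let $Q_1,Q_2,\dots$ be the remaining complementary components, with $Q_i$ of genus $h_i$ and with $b_i$ boundary circles. Additivity of the Euler characteristic gives $2\rho(Z)=2\rho(Z')+\sum b_i+\sum(2h_i-2+b_i)$, that is,
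\[
\rho(Z)-\rho(Z')=\sum_i(h_i+b_i-1).
\]
No $Q_i$ is a disc, a sphere or a closed torus, so every summand is positive. If the sum is at most $1$, there is at most one $Q_i$, and it is an annulus, a handle, or a closed surface of genus $2$. For $a$ as in the statement, $\varphi(a)$ misses $F(Z')$ and is nonseparating in a component of genus at least $3$. So it lies in $Q_1$, which is a handle or a nonseparating annulus. The latter is contained in a handle.
\end{proof}

Let $Z$ have genus $k\ge k_0$. We call $Z$ \emph{tight} if $\rho(Z')\ge\rho(Z)-1$ for every block $Z'\subset Z$ of genus $k-1$. We call it \emph{weakly tight} if this inequality holds whenever $Z'$ is the complement in $Z$ of a handle. By monotonicity of $\rho$, tight subsurfaces are weakly tight. Recall that two distinct nonseparating curves in a handle always intersect. So Lemma \ref{drop} gives:
\begin{itemize}
\item[(T1)] If $Z$ is weakly tight, $\psi$ sends the good curves of any handle into a single handle.
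\item[(T2)] If $Z$ is tight and $a,a'$ are disjoint good curves cobounding an annulus in $\wh Z$, then $\psi(a)=\psi(a')$.
\end{itemize}

\subsection{Topological data from a tight subsurface}\label{sub:data}

In this subsection $Z$ is weakly tight of genus $k$. We write $\wh F=\wh F(Z)$, and orient $Z$ and $\wh F$.

\begin{Lema}\label{dual}
If $a$ and $b$ are good and dual, then $\psi(a)$ and $\psi(b)$ are dual.
\end{Lema}

\begin{proof}
Put $A=\psi(a)$ and $B=\psi(b)$. By Lemma \ref{large}(2) there is a good $a'\in\D(b)$ with $i(a,a')=0$ and $A':=\psi(a')\notin\{A,B\}$. By (T1) there are handles $T\supset A\cup B$ and $T'\supset A'\cup B$. So $A'$ intersects $B$. It does not intersect $A$, hence $A\ne B$ and $p:=i(A,B)\ge1$.

Suppose $p\ge2$, and make all curves and boundaries geodesic in $\wh F$. The complement of $A\cup B$ in $T$ consists of $p-1$ rectangles and one annulus containing $\partial T$. Each arc of $B\setminus A$ borders two different regions, and hence at least one rectangle. As $A'$ crosses $B$ and misses $A$, some arc of $A'\setminus B$ runs across a rectangle, parallel to an arc of $A\setminus B$. Now $T$ is isotopic to a regular neighbourhood of the union of $B$ with any one arc of $A\setminus B$, and likewise for $T'$ and $A'$. Thus $T=T'$. This is impossible, since $A$ and $A'$ are distinct and disjoint.
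\end{proof}

Let $c\in\N(Z)$. We say $y\in\D(c)$ is \emph{adapted to $c$} if $y$ and $\tau_y(c)$ are good. If $E$ is the set of bad curves, \eqref{braid} shows that every element of $\D(c)$ outside $E\cup\tau_c(E)$ is adapted to $c$. Therefore \emph{a large set of curves dual to each of $c_1,\dots,c_m$, where $m<\kappa$, contains a curve adapted to all of them}.

\begin{Lema}\label{sign}
After possibly reversing the orientation of $\wh F$, we have $\psi(\tau_b(a))=\tau_{\psi(b)}(\psi(a))$ whenever $a$ is good and $b$ is adapted to $a$.
\end{Lema}

\begin{proof}
By (T1) and Lemma \ref{dual}, the images of $a$, $b$ and $\tau_b(a)$ are pairwise dual curves in one handle. Hence $\psi(\tau_b(a))=\tau_{\psi(b)}^{\epsilon}(\psi(a))$ for a unique sign $\epsilon=\epsilon(b,a)$.

Fix a good $b$. The curves $a$ for which $\epsilon(b,a)$ is defined form the complement in $\D(b)$ of a small set. Let $a$ and $a'$ be two disjoint ones. If their signs were opposite, $\psi(\tau_b(a))$ and $\psi(\tau_b(a'))$ would have algebraic intersection number $\pm2$, although $\tau_b(a)$ and $\tau_b(a')$ are disjoint. By Lemma \ref{connected}, the sign depends only on $b$, and we call it $\epsilon(b)$.

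Let $b$ be adapted to a good $a$, and put $d=\tau_b(a)$. Then $\tau_a(d)=b$, so by \eqref{braid}
\[
\psi(b)=\tau_{\psi(a)}^{\epsilon(a)}(\psi(d))=\tau_{\psi(a)}^{\epsilon(a)-\epsilon(b)}(\psi(b)),
\]
and $\epsilon(a)=\epsilon(b)$. By Lemma \ref{large}(1), two disjoint good curves have a common adapted curve, and thus the same sign. By Lemma \ref{connected}, the good curves of $\D(c)$ then have a common sign, for each $c\in\N(Z)$. By Lemma \ref{large}(1) this sign is the same for disjoint $c$ and $c'$. As $\N(Z)$ is connected, $\epsilon$ is constant.
\end{proof}

We now extend $\psi$ to the bad curves by moving them to general position, in the spirit of Weil's extension of birational group laws \cite{Weil}.

\begin{Lema}\label{extension}
The map $\psi$ extends to a map $\Psi\colon\N(Z)\to\N(\wh F)$ that preserves intersection numbers $0$ and $1$, and satisfies
\begin{equation}\label{equiv}
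\Psi(\tau_a(b))=\tau_{\Psi(a)}(\Psi(b))\qquad\text{for all }a,b\in\N(Z).
\end{equation}
\end{Lema}

\begin{proof}
\emph{Definition.} For $y$ adapted to $c$, put $\Psi_y(c)=\tau_{\psi(y)}^{-1}(\psi(\tau_y(c)))$. Let $y$ and $y'$ be disjoint and adapted to $c$. By Lemma \ref{large}(2) there is a curve $z$, intersecting neither of them, that is adapted to $c$, $\tau_y(c)$ and $\tau_{y'}(c)$. Applying Lemma \ref{sign} in two ways to the good curve $\tau_z\tau_y(c)=\tau_y\tau_z(c)$, we get
\[
\tau_{\psi(z)}(\psi(\tau_y(c)))=\tau_{\psi(y)}(\psi(\tau_z(c))).
\]
The two twists commute, so $\Psi_y(c)=\Psi_z(c)$. Likewise $\Psi_{y'}(c)=\Psi_z(c)$. By Lemma \ref{connected}, $\Psi(c):=\Psi_y(c)$ does not depend on $y$. By Lemma \ref{sign}, $\Psi$ extends $\psi$. If $i(c,c')=0$, computing with a curve adapted to both shows that $i(\Psi(c),\Psi(c'))=0$. In particular, for good $y$,
\begin{equation}\label{move}
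\Psi(\tau_y(c))=\tau_{\psi(y)}(\Psi(c))\quad\text{if $y$ is adapted to $c$ or $i(y,c)=0$.}
\end{equation}

\emph{Dual pairs.} Let $a$ and $b$ be dual. We show that their images are dual and that \eqref{equiv} holds. A curve dual to one of $a,b$ and disjoint from the other is dual to $\tau_a(b)$, by \eqref{braid}. So Lemma \ref{large}(2) gives $y$ disjoint from $b$ and adapted to $a$ and $\tau_a(b)$. By \eqref{move}, we may replace the triple $(a,b,\tau_a(b))$ by its image under $\tau_y$, which makes $a$ good. We repeat this with a curve disjoint from $a$ and adapted to $b$ and $\tau_a(b)$. Now all three curves are good, and Lemmas \ref{dual} and \ref{sign} apply.

\emph{Arbitrary pairs.} Fix $a$. Choose $H\subset\N(Z)$ containing $a$, whose curves pairwise intersect at most once and whose twists generate $\Mod(Z)$. Let $H^*$ be the closure of $H$ under the operation $(b,c)\mapsto\tau_b(c)$ on dual pairs. For $h\in H$ we have $\tau_h^{\pm1}(H)\subset H^*$ by \eqref{braid}, and hence $\tau_h^{\pm1}(H^*)\subset H^*$. As $\Mod(Z)$ is transitive on $\N(Z)$, we get $H^*=\N(Z)$. The maps $\Psi\circ\tau_a$ and $\tau_{\Psi(a)}\circ\Psi$ agree on $H$, and both respect the operation. So they are equal.
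\end{proof}

The last step uses the familiar recognition of a homeomorphism from a chain of curves (cf.\ \cite{AS}).

\begin{Prop}\label{standard}
If $Z$ is tight of genus $k$, then $\varphi$ is $2K$-standard on $Z$ and $\rho(Z)\ge k-1$.
\end{Prop}

\begin{proof}
Let $c_1,\dots,c_{2k}$ be a chain in $Z$, so that consecutive curves are dual and the others are disjoint. Its regular neighbourhood $Z_0$ is a block of genus $k$. The curves $\Psi(c_i)$ also form a chain, so there is an orientation-preserving embedding $f\colon Z_0\to\wh F$ with $f(c_i)=\Psi(c_i)$.

Let $d$ and $d'$ be the boundary curves of a regular neighbourhood of $c_1\cup c_2\cup c_3$. Both are dual to $c_4$. The chain relation $(\tau_{c_1}\tau_{c_2}\tau_{c_3})^4=\tau_d\tau_{d'}$ and \eqref{equiv} give
\[
\tau_{\Psi(d)}\tau_{\Psi(d')}(\Psi(c_4))=(\tau_{\Psi(c_1)}\tau_{\Psi(c_2)}\tau_{\Psi(c_3)})^4(\Psi(c_4))=\tau_{f(d)}\tau_{f(d')}(\Psi(c_4)).
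\]
The curves $\Psi(d)$ and $\Psi(d')$ miss $f(c_1\cup c_2\cup c_3)$. So no two of $\Psi(d),\Psi(d'),f(d),f(d')$ intersect, and all four are dual to $\Psi(c_4)$. A multitwist moves every curve that intersects its support \cite[Lemma 4.2]{IvBook}. Hence $\Psi(d)\in\{f(d),f(d')\}$. The hyperelliptic involution of $Z_0$ preserves each $c_i$ and exchanges $d$ and $d'$, so we may assume $\Psi(d)=f(d)$. The twists along $c_1,\dots,c_{2k},d$ are Humphries' generators of $\Mod(Z_0)$. By \eqref{equiv}, $\Psi$ agrees with $f$ on all nonseparating curves of $Z_0$.

Let $a$ and $a'$ be disjoint nonseparating curves cobounding an annulus in $\wh Z$. Twisting along a curve adapted to both and using (T2), we get $\Psi(a)=\Psi(a')$. We use this twice.

First take $a$ and $a'$ bounding a pair of pants with $\partial Z_0$. Then $f(a)$ and $f(a')$ cobound an annulus in $\wh F$. One side of $f(a\cup a')$ has genus $k-1$, so the annulus is the other side, and $f(\partial Z_0)$ bounds a disc. Thus $f$ extends to a homeomorphism $\wh Z\to\wh Y$, where $Y$ is a component of $F(Z)$. In particular $\rho(Z)\ge k-1$.

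Second, a generic isotopy in $\wh Z$ crosses the holes one at a time, so $\Psi(a)$ depends only on the class of $a$ in $\wh Z$. Every such class has a representative in $Z_0$. Hence $\psi(a)=f(a)$ for all good $a$. The bad curves and the separating curves together have chromatic number at most $2K$.
\end{proof}

\subsection{Proof of Theorem \ref{TheoA}}

\begin{Lema}\label{descent}
Let $W\subset S_1$ be a subsurface of genus $m$ with $m-\rho(W)/2\ge k_0$. Then $W$ contains a tight subsurface $Z$ of genus $k\ge2m-1-\rho(W)$, with $Z=W$ if $k=m$. In particular $\rho(W)\ge m-1$.
\end{Lema}

\begin{proof}
Start with $Z=W$. As long as $Z$ is not tight, replace it by a block in $Z$ of genus one less, for which $\rho$ is smaller by at least $2$. At every stage the genus $k$ of $Z$ satisfies $0\le\rho(Z)\le\rho(W)-2(m-k)$, and so $k\ge k_0$. Hence the process stops at a tight $Z$. Proposition \ref{standard} then gives $k-1\le\rho(W)-2(m-k)$, which is the stated bound. The last claim follows from $k\le m$.
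\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{TheoA}}]
Since $k_0=O(\log\kappa)$, we can choose $C$ so that \eqref{range} implies
\begin{equation}\label{room}
g_1-g_2/2\ge k_0+1.
\end{equation}
Then Lemma \ref{descent} applies to $W=S_1$. It gives $\rho(S_1)>0$, hence $\rho(S_1)\le g_2-1$, and a tight subsurface $Z$ of genus $k\ge2g_1-g_2$. As $k\le g_1$, we have $g_1\le g_2$, and $Z=S_1$ in case of equality. By Proposition \ref{standard}, $\varphi$ is $(C_0\kappa\log\kappa)$-standard on $Z$.
\end{proof}

\subsection{Proof of Theorem \ref{TheoB}}

\begin{proof}[\textbf{Proof of Theorem \ref{TheoB}}]
Suppose the two inequalities hold. Repeated puncturing gives an edge-preserving map from $\C(S_1)$ to $\C(S_{g_1,n_2+2(g_2-g_1)})$. Joining $g_2-g_1$ pairs of punctures by tubes embeds the latter graph in $\C(S_2)$. This does not use \eqref{range}.

Conversely, let $\varphi$ be edge-preserving. Theorem \ref{TheoA} gives $g_1\le g_2$, so we may assume $n:=n_1\ge1$. Starting from $S_1$, remove handles for as long as a removal lowers $\rho$ by at least $2$. By \eqref{room}, this stops at a weakly tight subsurface $Z$, which contains all the punctures.

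Choose disjoint curves $a_0,\dots,a_n\in\N(Z)$ such that consecutive ones cobound a once-punctured annulus. Lemma \ref{realise}, with $j$ crossing these annuli, gives a large set of curves dual to every $a_r$. As $n+1<\kappa$, one of them, $b$, is adapted to every $a_r$. Replacing each $a_r$ by $\tau_b(a_r)$, we may assume that the $a_r$ are good. By Lemma \ref{dual}, $\varphi(b)$ meets each $\varphi(a_r)$ an odd number of times.

Cut $S_2$ along the $n+1$ distinct disjoint curves $\varphi(a_r)$. The curve $\varphi(b)$ crosses the boundary of each resulting piece $P_i$ an even number of times. So $P_i$ has an even number $2m_i\ge2$ of boundary circles, and $\sum m_i=n+1$. If $h_i$ is the genus of $P_i$, then
\[
|\chi(P_i)|\ge\max(1,2h_i-2+2m_i)\ge
\begin{cases}m_i&\text{if }h_i=0,\\ 2(h_i-1)+m_i+1&\text{if }h_i\ge1.\end{cases}
\]
Let $W\subset S_1$ be a block of genus $g_1-1$ disjoint from all the $a_r$. By \eqref{room} and Lemma \ref{descent}, $\rho(W)\ge g_1-2$. Each component of $F(W)$ lies in some $P_i$, so $\sum_{h_i\ge1}(h_i-1)\ge g_1-2>0$. Adding up,
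\[
2g_2-2+n_2\ge(n+1)+2(g_1-2)+1=2g_1-2+n_1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{TheoC}}\label{sub:C}

Now $K\ge2$ is arbitrary. Put $t=q^4\lceil\log_2(K+1)\rceil$ and $u=2t+1$. A \emph{crossed pair} consists of finite sets of curves $X$ and $X'$, both of chromatic number greater than $K$, such that every curve of $X$ is dual to every curve of $X'$. Every block of genus $u$ contains one: apply Lemma \ref{realise} to two disjoint blocks of genus $t$, with arcs that cross once.

Suppose $\varphi$ is $K$-standard on a subsurface containing a crossed pair. Then some $x\in X$ and $x'\in X'$ are not exceptional, so $i(\varphi(x),\varphi(x'))$ is odd. In each construction we make all these intersection numbers even.

\begin{proof}[\textbf{Proof of Theorem \ref{TheoC}}]
(1) Fix a double covering $S_{2g-1,0}\to S_{g,0}$. Any choice of one component of the preimage of each curve defines an edge-preserving map. Over a block, the covering is either trivial or given by intersection modulo $2$ with a nonseparating curve. So every subsurface of genus greater than $u$ contains a block of genus $u$ over which it is trivial.

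Enumerate these blocks up to isotopy as $V_1,V_2,\dots$. Choose a crossed pair $(X_i,X_i')$ in $V_i$ that contains no previously chosen curve; this can be arranged with a high power of a pseudo-Anosov map of $V_i$. Lift $X_i$ to one sheet over $V_i$ and $X_i'$ to the other, and lift the remaining curves arbitrarily. The images of $X_i$ and $X_i'$ are then disjoint.

\medskip
(2) Put $e=h-g$ and $j=e-u$. If $j\le0$ any edge-preserving map will do, so assume $j\ge1$. Note that $j<g/2$ and $u<g-j$. Split $S_{h,0}$ into blocks $\Sigma'$ and $\Sigma$ of genera $g$ and $e$. Puncturing gives an edge-preserving map $\varphi_0\colon\C(S_{g,0})\to\C(\Sigma')$. We represent all curves and boundaries by geodesics.

Enumerate the blocks of genus $g-j$ in $S_{g,0}$ as $Z_1,Z_2,\dots$, and let $U_i$ be the complementary block of $Z_i$. We successively choose blocks $V_i\subset Z_i$ of genus $u$ and crossed pairs $(X_i,X_i')$ in $V_i$, containing no previously chosen curve, such that:
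\begin{itemize}
\item[($\dagger$)] If $x\in X_i$, $y\in X_l$ with $l<i$, and some curve not contained in $U_i$ intersects neither $x$ nor $y$, then $y\subset U_i$.
\end{itemize}
To see that this is possible, recall that curves not contained in $U_i$ have nonempty subsurface projection to $\C(Z_i)$, and that disjoint curves have uniformly close projections \cite[Section 2]{MM2}. Pseudo-Anosov maps of $Z_i$ have positive translation length on $\C(Z_i)$ \cite{MM1}. So a high power of one moves $X_i$ far from the projections of the finitely many earlier curves.

Next we define embeddings $f_i\colon V_i\to\Sigma$ inductively. Given $i$, let $A_l$ be the set of curves of $X_l$ contained in $U_i$, for $l<i$. Let $\Sigma_i$ be the component of $\Sigma\setminus\bigcup_{l<i}f_l(A_l)$ that contains $\partial\Sigma$. We claim that $\Sigma_i$ has genus at least $u$. Granting this, we let $f_i$ be any embedding into $\Sigma_i$.

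To prove the claim, consider only the indices with $A_l\ne\emptyset$. If $l<l'$ are two of them, then $A_l\subset U_{l'}$. Indeed, $Z_i$ has genus greater than $j$, so it contains a curve not contained in $U_{l'}$. That curve misses $A_l\cup A_{l'}$, and ($\dagger$) applies. Let $u-d_l$ be the genus of the component of $V_l\setminus A_l$ containing $\partial V_l$; this does not depend on the metric.

Remove the sets $A_l$ from $S_{g,0}$ in increasing order, and follow the component that contains $Z_i$. When we come to $A_l$, the block $Z_l$ misses the curves already removed. It also meets $Z_i$, as both have genus greater than $g/2$. So $V_l$ lies in the component being followed. As $Z_i$ does not fit inside $V_l$, removing $A_l$ lowers the genus of this component by exactly $d_l$. The final genus is at least $g-j$, so $\sum d_l\le j$.

Now remove the sets $f_l(A_l)$ from $\Sigma$ in the same order, and follow the component that contains $\partial\Sigma$. When we come to $f_l(A_l)$, this component contains $\Sigma_l\supset f_l(V_l)$, because all the earlier sets $A_{l''}$ lie in $U_l$. So its genus also drops by $d_l$. Hence $\Sigma_i$ has genus $e-\sum d_l\ge u$, as claimed.

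Define $\varphi=f_i$ on $X_i$ and $\varphi=\varphi_0$ elsewhere. The only edges that need checking join some $x\in X_i$ to some $y\in X_l$ with $l<i$. Then ($\dagger$), applied with the curve $x$ itself, gives $y\subset U_i$. So $f_l(y)$ lies outside $\Sigma_i\supset f_i(V_i)$, and is adjacent to $f_i(x)$. Thus $\varphi$ is edge-preserving, and it sends $X_i$ into $\Sigma$ and $X_i'$ into $\Sigma'$. Finally, every subsurface of genus greater than $2g-h+u=g-j$ contains some $Z_i$.

\medskip
(3) In a hyperbolic $S_{g,1}$ choose an ideal quadrilateral $Q$ whose complement has two components, each of genus at least $t$ and each attached to a pair of opposite sides. A closed geodesic crosses $Q$ in horizontal arcs, vertical arcs, and arcs cutting off a corner. A disjoint family of arcs cannot contain both a horizontal and a vertical one.

Add a handle inside $Q$ to obtain $S_{g+1,1}$. In the modified quadrilateral choose an arc $\eta$ from left to right and an arc $\eta'$ from top to bottom with algebraic intersection number $\pm2$. They are obtained by band-summing the obvious arcs with two suitably oriented dual curves of the handle. For a geodesic $a$, define $\varphi(a)$ by replacing its horizontal arcs with parallel copies of $\eta$ and its vertical arcs with parallel copies of $\eta'$, keeping the other arcs near the corners.

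This can be done simultaneously for two disjoint geodesics, so $\varphi$ preserves disjointness. Collapsing the handle takes $\varphi(a)$ to a curve homotopic to $a$. So $\varphi(a)$ is essential and $\varphi$ is injective.

Suppose $a$ and $b$ intersect, and take lifts to $\mathbb H^2$ that cross. Adding a handle to each lift of $Q$ gives a covering space of $S_{g+1,1}$. In it, the corresponding lifts of $\varphi(a)$ and $\varphi(b)$ are proper lines with diverging ends. Their algebraic intersection number is $\pm2$ if the original crossing is between a horizontal and a vertical arc, and $\pm1$ otherwise. Lifted isotopies preserve this number, so $i(\varphi(a),\varphi(b))\ne0$. Hence $\varphi$ is an isomorphism onto a full subgraph.

Finally, apply Lemma \ref{realise} to the two components of the complement of $Q$. This gives a crossed pair in which the curves of $X$ cross $Q$ once horizontally and those of $X'$ cross it once vertically. Their images have algebraic intersection number $\pm2$, so $\varphi$ is not $K$-standard on $S_{g,1}$.
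\end{proof}

\end{document}
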